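\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumerate}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bF}{\mathbf F}
\newcommand{\tX}{\widetilde X}
\newcommand{\hX}{\widehat X}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\mult}{mult}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
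\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[Murphy's law for punctual Hilbert and Quot schemes]{Murphy's law up to nilpotents for punctual Hilbert and Quot schemes in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_d$ be the reduced scheme over $\ZZ$ parameterizing the subschemes of $\A^3$ of length $d$ supported at the origin. We prove that every reduced scheme of finite type over $\ZZ$ is locally isomorphic to some $\cH_d$, in the Zariski topology and up to products with affine spaces. Hence these schemes have all reduced singularity types, and their irreducible components have all stable birational types. The algebras involved are complete intersections. The same holds for punctual Quot schemes of any rank and for nilpotent commuting matrices, in every dimension $n\geq3$. In characteristic zero, all reduced singularity types also appear on two-step nested Hilbert schemes of $\A^3$. The proof shows that a general complete intersection on a singular surface can stay concentrated at one point only if the self-intersection of the canonical cycle of the surface stays constant.
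\end{abstract}

\maketitle

\section*{Introduction}

Marked bases provide affine charts and explicit equations for Hilbert and Quot schemes in any characteristic. Albert, Bertone, Roggero and Seiler \cite{ABRS} developed them for modules in order to understand the geometry of a Quot scheme and of its special loci. For a constant Hilbert polynomial, the basic special locus is the \emph{punctual} one, where the quotient is supported at a given point. On a smooth surface it is irreducible \cite{Br,EL}. The present paper determines which local geometries and which stable birational types can occur from dimension three on.

Vakil \cite{Va} proved that many moduli spaces satisfy \emph{Murphy's law}: they have every singularity of finite type over $\ZZ$, up to smooth morphisms. For finite schemes, Erman \cite{Er} obtained this for homogeneous ideals in five variables with a fixed Hilbert function. Jelisiejew \cite{Je} obtained it up to retraction for the Hilbert scheme of points of $\A^{16}$. Farkas, Pandharipande and Sammartano \cite{FPS} found irrational components for $\A^n$ with $n\geq12$. They asked what happens for $n=3$, and whether a birational form of Murphy's law holds. The arguments of \cite{Je,FPS} rest on the vanishing of tangent vectors of negative degree, a method that has not been applicable in three variables (see \cite{Si}). The punctual Hilbert scheme of $\A^3$ has long been known to be reducible by dimension counts \cite{Ia,Gr}. However, \cite[Table 1]{JeP} lists it, together with the punctual Quot scheme and the nested Hilbert scheme of $\A^3$, among the spaces for which no component other than the main one has been described.

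We prove that, up to nilpotents and to products with affine spaces, every scheme of finite type over $\ZZ$ is Zariski locally a punctual Hilbert scheme of $\A^3$ (Theorem \ref{thm:main}). No retraction is involved and no Hilbert function is fixed: we describe a full neighbourhood of a point. This gives Murphy's law up to nilpotents for punctual Hilbert and Quot schemes in all dimensions $n\geq3$ (Corollary \ref{cor:quot}). It also shows that their components have every stable birational type (Corollary \ref{cor:bir}), which settles the punctual versions of both questions of \cite{FPS}. The bound on $n$ is optimal. The ideals that we use have three generators, so they are smooth points of the ambient Hilbert scheme.

After fixing notations (Section \ref{sec:not}), we count the parameters of a complete intersection $(F,g,h)$ on a resolution of the surface $F=0$ (Section \ref{sec:cycles}). The count is governed by the invariant $\kappa=-K^2$ of this surface. As a consequence, $\kappa$ cannot drop in a punctual deformation of a suitably general complete intersection.

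In Section \ref{sec:equi}, we show that constancy of $\kappa$ forces equimultiplicity for the surfaces we need. Over $\mathbb C$, the closest results are those of Laufer \cite{La} and Ishii \cite{Is}, who deduce from the constancy of $K^2$ the existence of a simultaneous canonical model. We give a direct proof, valid also in positive and mixed characteristic.

In Section \ref{sec:arr}, we construct surfaces whose deformations with constant $\kappa$ are those of a line arrangement. The use of Mn\"ev's universality theorem follows Vakil \cite{Va}. The idea of encoding equisingular plane curves in the tangent cone of a surface goes back to Luengo \cite{Lu}. The main theorem is proved in Section \ref{sec:main}, and its consequences in Section \ref{sec:cor}. Section \ref{sec:ex} contains an explicit example.

\section{Notations and Generalities}\label{sec:not}

We denote by $\Omega$ an algebraically closed field, by $\ell$ the length of a module, and by $\m$ the ideal $(x,y,z)$. Let $\cH_d\subset\Hilb^d(\A^3_\ZZ)$ be the closed locus of subschemes supported at the origin, \emph{with its reduced structure}. Its universal ideal contains $\m^d$.

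We write $\mathbf A_N$ for the affine space over $\ZZ$ of polynomials in $x,y,z$ of degree at most $N$, and $\nu$ for its relative dimension. A finite subscheme of $\A^3_\Omega$ of length $l$ imposes at least $\min(l,N+1)$ independent conditions on these polynomials.

For a point $\xi$ of a scheme of finite type over $\ZZ$, $\td(\xi)$ is the transcendence degree of its residue field over the prime field. It does not decrease under generization. For polynomials $g,h$ over an extension of $\Omega$, $\td_\Omega(g,h)$ is the transcendence degree over $\Omega$ of their coefficients.

The letter $R$ always denotes a complete discrete valuation ring with algebraically closed residue field and uniformizer $t$, possibly of mixed characteristic. We freely replace $R$ by a finite extension. Polynomials over $R$ are written in boldface and their reductions in ordinary type. Invariants of a generic fibre are computed geometrically.

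\begin{definition}
Let $B$ and $W$ be schemes and $b\in B$. We say that $(B,b)$ \emph{occurs stably} in $W$ if, for some $a,a'$, an open subscheme of $B\times\A^a$ that meets the fibre over $b$ is isomorphic to an open subscheme of $W\times\A^{a'}$.
\end{definition}

In this case the singularity type of $(B,b)$, in the sense of \cite{Va}, appears on $W$.

\begin{lemma}\label{lem:open}
Let $f\colon V\to W$ be a monomorphism of reduced schemes of finite type over $\ZZ$, and let $v\in V$. Assume that every morphism $\Spec R\to W$ sending the closed point to $f(v)$ lifts to $V$ after a finite extension of $R$. Then $f$ is an open immersion near $v$.
\end{lemma}

\begin{proof}
A monomorphism is unramified and has trivial residue field extensions, so $\widehat\cO_{W,f(v)}\to\widehat\cO_{V,v}$ is surjective. Each minimal prime of the first ring is the kernel of a local homomorphism to some $R$. By hypothesis, it contains the kernel of our surjection. The first ring is reduced, by excellence. Hence the surjection is an isomorphism, and $f$ is an \'etale monomorphism near $v$.
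\end{proof}

\section{Cycles, Multiplicities and Colengths}\label{sec:cycles}

Let $X=\{F=0\}\subset\A^3_\Omega$ pass through the origin and have at worst an isolated singularity there. We replace $X$ by the spectrum of its local ring $O$, which is normal and Gorenstein. Let $X^1$ be the blow-up of the origin, $\tX$ the minimal resolution, and $p_g=h^1(\cO_{\tX})$. A \emph{cycle} is a divisor supported on the exceptional curves of a resolution. The canonical class $K$ of $\tX$ is nef, and $K=-Z$ for a cycle $Z\geq0$. We set
\[
\kappa=\kappa(X)=-Z^2=K\cdot Z\in\ZZ_{\geq0}.
\]
The intersection form is negative definite, so every cycle $D_0$ on $\tX$ satisfies
\begin{equation}\label{eq:CS}
K\cdot D_0\leq\sqrt{\kappa\cdot(-D_0^2)}.
\end{equation}
We use the following vanishing theorem, which holds in every characteristic.

\begin{theorem}\cite[Theorem 10.4]{Ko}\label{thm:van}
Let $\cL$ be a line bundle on a resolution $\hX$ of $X$. If $\cL\cdot\Gamma\geq K_{\hX}\cdot\Gamma$ for every exceptional curve $\Gamma$, then $H^1(\hX,\cL)=0$.
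\end{theorem}

Let $\hX\to\tX$ be a sequence of point blow-ups, and let $E_i^*$ be the total transforms of their exceptional curves. We write a cycle $D\geq0$ on $\hX$ as $D=D_0+\sum\mu_iE_i^*$, where $D_0$ is pulled back from $\tX$, and we put $\fa_D=H^0(\cO(-D))\subset O$. The cohomology sequence of $\cO(-D)\subset\cO$ and Riemann--Roch on $D$ give
\begin{equation}\label{eq:RR}
\ell(O/\fa_D)=\chi(\cO_D)+p_g-h^1(\cO(-D)),\qquad
2\chi(\cO_D)=-D_0^2-K\cdot D_0+\sum\mu_i(\mu_i+1).
\end{equation}
Suppose that $\cO(-D)$ has a section which vanishes on no exceptional curve. The cokernel of this section has affine support, so $H^1(\cO)\to H^1(\cO(-D))$ is onto. In this case
\begin{equation}\label{eq:low}
\ell(O/\fa_D)\geq\chi(\cO_D).
\end{equation}

For an $\m$-primary ideal $\fb\subset O$, we blow up its base points on $\tX$ until $\fb\cO_{\hX}=\cO(-D)$. This defines $D_0$ and the $\mu_i\geq1$. The Hilbert--Samuel multiplicity of $\fb$ is $\mult(\fb)=-D_0^2+\sum\mu_i^2$. The unit ideal is given multiplicity zero.

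\begin{lemma}\label{lem:ideal}\
\begin{enumerate}[(i)]
\item Every $\m$-primary ideal $\fb$ satisfies $\mult(\fb)-2\ell(O/\fb)\leq K\cdot D_0-\sum\mu_i$.
\item For $n\geq1$ we have $2\ell(O/\fa_{nZ})\leq(n^2-n)\kappa+2p_g$ and $\mult(\fa_{nZ})\geq n^2\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item (i) follows from $\fb\subset\fa_D$ and \eqref{eq:low}. The first inequality of (ii) follows from \eqref{eq:RR}. The cycle $D_0$ of $\fa_{nZ}$ is at least $nZ$, so $K\cdot D_0\geq n\kappa$, and \eqref{eq:CS} gives the second one.
\end{proof}

Now let $g,h$ be polynomials of degree at most $N$ over an algebraically closed extension of $\Omega$. Assume that the curve $F=g=0$ is reduced at the origin, and that $(F,g,h)$ has colength $d\geq1$ there. Let $Q=O/(g)$, let $\widetilde Q$ be its normalization and let $\delta=\ell(\widetilde Q/Q)$.

Let $D_0$ be the exceptional part of the divisor of $g$ on $\tX$. We blow up the singular points of the strict transform of the curve until it is smooth. Let $\mu_i\geq2$ be their multiplicities and $D=D_0+\sum\mu_iE_i^*$. By adjunction, the dualizing sheaf of the strict transform on $\tX$ is that of $Q$ twisted by $-Z-D_0$. Therefore
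\begin{equation}\label{eq:delta}
2\delta=-D_0^2+K\cdot D_0+\sum\mu_i(\mu_i-1).
\end{equation}

\begin{proposition}\label{prop:count}
In the above setting, assume $N\geq\max(d,3\delta)$.
\begin{enumerate}[(i)]
\item We have $\td_\Omega(g,h)\leq2\nu-d+K\cdot D_0-\sum(\mu_i-1)$.
\item If $H^1(\cO(-D))=0$ and $N\geq3\delta+p_g$, then $\td_\Omega(g,h)\leq2\nu-d+K\cdot D_0-p_g$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $s$ be the number of points blown up. Each of them lies in the fibre over the origin of the preceding surface, which has dimension at most one. Hence $\fa_D$ is defined over a field of transcendence degree at most $s$ over $\Omega$. By \eqref{eq:RR} and \eqref{eq:delta},
\[
\chi(\cO_D)=\delta-K\cdot D_0+\sum\mu_i\leq3\delta.
\]
The polynomial $g$ lies in $\fa_D$ and gives a section as required for \eqref{eq:low}. Thus $\td_\Omega(g)\leq s+\nu-\chi(\cO_D)$. Under the hypotheses of (ii), \eqref{eq:RR} improves this bound by $p_g$.

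The ideal $Q\cap h\widetilde Q$ depends only on the orders of $h$ on the branches. So it is defined over the algebraic closure of the field generated by $g$ over $\Omega$. Its colength is at least $\ell(Q/hQ)-\ell(h\widetilde Q/hQ)=d-\delta$. Hence $h$ has transcendence degree at most $\nu-d+\delta$ over that field. We obtain both statements by adding the two bounds.
\end{proof}

\section{Equimultiplicity from the canonical cycle}\label{sec:equi}

If $F$ has order $e$ and initial form $F_e$, we call $C=\{F_e=0\}\subset\PP^2$ the \emph{tangent curve} of $X$. It is the exceptional divisor of $X^1$.

\begin{theorem}\label{thm:equi}
Let $\bF\in R[x,y,z]$. Assume that $X=\{F=0\}$ has an isolated singularity of multiplicity $e$ at the origin, that its tangent curve $C$ is reduced, that $\tX$ dominates $X^1$, and that $K\cdot\Gamma>0$ for every exceptional curve $\Gamma\subset\tX$. Let $\sigma_1,\dots,\sigma_s$ be distinct sections of $\{\bF=0\}$ through the origin of the closed fibre, and let $\kappa'$ be the sum of the invariants $\kappa$ of the generic fibre at these sections.
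\begin{enumerate}[(i)]
\item We have $\kappa'\leq\kappa(X)$.
\item If $\kappa'=\kappa(X)$, and if $s=1$ or $C$ is irreducible, then $\bF$ has multiplicity $e$ along one of the $\sigma_j$.
\end{enumerate}
\end{theorem}

\begin{proof}
The generic fibre has isolated singularities near the origin, so $\kappa'$ is defined. We assume $\kappa'\geq\kappa=\kappa(X)>0$ and let $n$ be a large integer. All implied constants are independent of $n$. The proof has four steps.

\smallskip
\textbf{Step 1: a limit ideal.} Let $\mathcal A$ be the local ring of $\{\bF=0\}$ at the origin of the closed fibre. It is normal of dimension three, and $\mathcal A/t\mathcal A=O$. Let $\fc_j$ be the ideal $\fa_{nZ}$ of the generic fibre at $\sigma_j$, and let $\mathfrak A\subset\mathcal A$ be the intersection of the preimages of the $\fc_j$. Then $\mathcal A/\mathfrak A$ is finite and free over $R$. Hence $\fb=\mathfrak AO$ has colength equal to the sum of the colengths of the $\fc_j$. By Lemma \ref{lem:ideal} (ii),
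\begin{equation}\label{eq:colb}
2\ell(O/\fb)\leq(n^2-n)\kappa'+O(1).
\end{equation}

Let $\mathcal Y$ be the normalized blow-up of $\mathfrak A$. A set of generators of $\mathfrak A$ defines a morphism $\varphi\colon\mathcal Y\to\PP^r_R$, finite on each fibre over $\Spec\mathcal A$. We call \emph{vertical} the two-dimensional components of the fibre over the closed point. We claim that $\theta=\mult(\fb)-n^2\kappa'$ is non-negative and that
\begin{equation}\label{eq:vert}
\deg\varphi(V)\leq\theta\quad\text{for every vertical }V.
\end{equation}

Take two general linear combinations of the generators of $\fb$ and lift them to $U',U''\in\mathfrak A$. They generate a reduction of $\fb$, so $\mathcal A/(U',U'')$ is generated by $\mult(\fb)$ elements over $R$. Its generic fibre has length at least $\mult(\fc_j)$ at $\sigma_j$. This gives $\theta\geq0$.

The corresponding linear subspace of $\PP^r_R$ pulls back to a subscheme $\mathcal W\subset\mathcal Y$, finite over $R$, which meets $V$ in at least $\deg\varphi(V)$ distinct points. Since $\mathcal W$ is cut out by two equations and $R$ is complete, these points are specializations of distinct points of the generic fibre of $\mathcal W$. None of the latter lies over a $\sigma_j$. Indeed, the fibres over the generic points of the $\sigma_j$ specialize to curves, and a general linear subspace of codimension two avoids their images. So they are further points of the generic fibre of $\mathcal A/(U',U'')$, and \eqref{eq:vert} follows.

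Let $D_0$ and $\mu_i$ be attached to $\fb$. Lemma \ref{lem:ideal} (i), \eqref{eq:colb} and \eqref{eq:CS} give
\[
n\kappa'+\theta+\sum\mu_i-O(1)\leq K\cdot D_0\leq\sqrt{\kappa(n^2\kappa'+\theta)}\leq n\kappa'+\frac\theta{2n}.
\]
Hence $\theta$ and $\sum\mu_i$ are bounded. Letting $n$ grow, we get $\kappa'=\kappa$. This proves (i).

\smallskip
\textbf{Step 2: the map defined by $\fb$.} We now have $K\cdot D_0=n\kappa+O(1)$ and $-D_0^2=n^2\kappa+O(1)$. So $-(D_0-nZ)^2=O(n)$, and the coefficients of $D_0-nZ$ are $O(\sqrt n)$. Therefore the degree of $\cL=\cO_{\tX}(-D_0)$ on every exceptional curve tends to infinity. By \eqref{eq:low} and \eqref{eq:colb}, the length of $\fa_{D_0}/\fb$ is bounded. Let $E$ be the reduced exceptional divisor of $\tX$. By Theorem \ref{thm:van}, $\fa_{D_0}$ surjects onto $H^0(E,\cL)$. Thus the image of $\fb$ in this space has bounded codimension.

Fix a component $\Gamma$ of $C$, viewed as a curve on $\tX$. The sections in the image of $\fb$ that vanish on $E-\Gamma$ form a space of dimension at least $\cL\cdot\Gamma-O(1)$. Write $\varphi$ also for the map $\hX\to\PP^r$ defined by $\fb$. For large $n$ we deduce three facts.
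\begin{enumerate}[(a)]
\item The curve $\varphi(\Gamma)$ spans a linear space of dimension at least $\cL\cdot\Gamma-O(1)$. Its degree is then at least this number, so $\Gamma\to\varphi(\Gamma)$ is birational.
\item No other exceptional curve of $\hX$ maps onto $\varphi(\Gamma)$. Those coming from $\tX$ are separated from $\Gamma$ by the sections above, and the others have degree at most $\sum\mu_i$.
\item The curve $\varphi(\Gamma)$ lies in no $\varphi(V)$ with $V$ vertical. Indeed, by \eqref{eq:vert} the irreducible surface $\varphi(V)$ spans a space of dimension at most $\theta+1$.
\end{enumerate}

\smallskip
\textbf{Step 3: a regular point of $\mathcal Y$.} The strict transform $X^\sharp\subset\mathcal Y$ of $X$ is finite and birational over the blow-up of $\fb$. Hence there is a morphism $\hX\to X^\sharp$. Let $\eta$ be the image of the generic point of $\Gamma$, and let $\mathcal B=\cO_{\mathcal Y,\eta}$.

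The divisor of $t$ is the sum of $X^\sharp$ and of multiples of vertical surfaces. By (c), only $X^\sharp$ passes through $\eta$. As $\mathcal B$ is normal, we get $\mathcal B/t\mathcal B=\cO_{X^\sharp,\eta}$. By (b), the valuation ring $\cO_{\tX,\Gamma}$ is finite over this ring. By (a), it has the same residue field. Choose the coordinates so that $\Gamma\not\subset\{x=0\}$. Since $C$ is reduced, $x$ is a uniformizer of $\cO_{\tX,\Gamma}$. Nakayama's lemma now gives $\mathcal B/t\mathcal B=\cO_{\tX,\Gamma}$. So $\mathcal B$ is regular, with parameters $t$ and $x$.

\smallskip
\textbf{Step 4: the initial form of $\bF$.} The ideal $\mathfrak A\mathcal B$ is principal, proper, and not contained in $t\mathcal B$. Let $\mathfrak p$ be a prime of height one containing it. Then $t\notin\mathfrak p$, so $\mathfrak p\cap\mathcal A$ is the ideal of some $\sigma_j$. Translate $\sigma_j$ to the zero section, which changes $x,y,z$ by multiples of $t$. Then $x,y,z\in\mathfrak p$, and hence $\mathfrak p=x\mathcal B$.

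Let $\bF_m$ be the initial form of $\bF$ in these coordinates. Dividing the equation $\bF=0$ by $x^m$, we obtain $\bF_m(1,y/x,z/x)=0$ in $\mathcal B/x\mathcal B$. This is a discrete valuation ring with uniformizer $t$, and its residue field is the function field of $\Gamma$. We divide $\bF_m$ by the highest possible power of $t$ and reduce modulo $t$. The result is a non-zero form of degree $m$ vanishing on $\Gamma$.

Under the hypotheses of (ii), the same $\sigma_j$ serves for all components of $C$. Hence $m\geq e$. The opposite inequality holds because $F$ has order $e$.
\end{proof}

\section{Surface singularities attached to line arrangements}\label{sec:arr}

From now on, we fix a reduced affine scheme $B$ of finite type over $\ZZ$ and a point $b\in B$. The \emph{type} of an arrangement of distinct labelled lines in $\PP^2$ is the list of its concurrent triples. We use Mn\"ev's theorem in the following form, which is projectively dual to the usual one.

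\begin{theorem}\cite[Th\'eor\`eme I.14]{Laf}\label{thm:mnev}
There is a type, containing four lines in general position, whose scheme of realizations is isomorphic to $\mathrm{PGL}_3\times U$, where $U$ is an open subscheme of some $B\times\A^a$ surjecting onto $B$.
\end{theorem}

On each line $L_j$ of such an arrangement we choose $\dim B+3$ further labelled points, distinct and lying on no other line. Let $p_1,\dots,p_r$ be these points together with all the intersection points of the lines. Let $k_j\geq\dim B+3$ be the number of the $p_i$ on $L_j$. These configurations are parameterized by a reduced scheme $\mathcal P$, which is covered by open subschemes of affine spaces over $B$. Let $\pi\in\mathcal P$ be the generic point of the fibre over $b$.

Given integers $e,m_1,\dots,m_r$, a configuration and $j\geq0$, let $V_j$ be the space of forms of degree $e+j$ having multiplicity at least $m_i-j$ at each $p_i$. Let $F=\sum F_{e+j}$ have order $e$. In the chart $y=xu$, $z=xv$, the blow-up $X^1$ has equation
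\[
F^1=\sum_{j\geq0}x^jF_{e+j}(1,u,v).
\]
Thus $F\in\bigoplus V_j$ if and only if $X^1$ has multiplicity at least $m_i$ at each $p_i$.

\begin{definition}
A polynomial $F\in\bigoplus V_j$ is \emph{good} if the following conditions hold.
\begin{enumerate}[(i)]
\item Its tangent curve is the union of the $L_j$ and of an irreducible curve $G$. It has an ordinary $m_i$-fold point at each $p_i$ and no other singular point.
\item The tangent curve of $X^1$ at each $p_i$ is smooth of degree $m_i$.
\end{enumerate}
\end{definition}

For good $F$, blowing up the points $p_i\in X^1$ resolves $X$. The exceptional curves are smooth. They are the $L_j$, the normalization of $G$, and plane curves $\Phi_i$ of degree $m_i$. The ideal $\m$ defines their reduced sum $E$. Adjunction gives $Z=(e-2)E+\sum(m_i-2)\Phi_i$. Hence
\begin{equation}\label{eq:K}
K\cdot\Phi_i=m_i(m_i-2),\qquad K\cdot\Gamma=(e-2)\deg\Gamma-\sum_i(m_i-2)\mult_{p_i}\Gamma
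\end{equation}
for every component $\Gamma$ of the tangent curve. If these numbers are positive, the resolution is minimal and
\begin{equation}\label{eq:inv}
\kappa=e(e-2)^2+\sum m_i(m_i-2)^2,\qquad p_g=\binom e3+\sum\binom{m_i}3.
\end{equation}
The second formula follows from the Leray sequence, since the blow-up of a point of multiplicity $m$ on a surface in a smooth threefold has $h^1(\cO)=\sum_{j\leq m}h^2(\cO_{\PP^2}(-j))=\binom m3$.

\begin{proposition}\label{prop:good}
There are integers $e$ and pairwise distinct $m_i\geq3$ such that:
\begin{enumerate}[(i)]
\item all the spaces $V_j$ have constant dimension on a neighbourhood of $\pi$;
\item over a geometric point at $\pi$, a general $F\in\bigoplus_{j\leq\max m_i}V_j$ is good;
\item all the numbers \eqref{eq:K} are larger than $\dim B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We blow up the points $p_i$ in $\PP^2$, over a geometric point at $\pi$. Let $\lambda$ be the class of a line and let $\varepsilon_i$ be the exceptional curves. The strict transforms $\widetilde L_j$ are disjoint, and $\widetilde L_j^2=1-k_j$. For an ample class $A$, we set
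\[
\mathcal G=A+\sum_j\frac{A\cdot\widetilde L_j}{k_j-1}\,\widetilde L_j,\qquad
\mathcal C=\mathcal G+\sum_j\widetilde L_j=e\lambda-\sum_im_i\varepsilon_i,\qquad
\mathcal C_1=\mathcal C+\lambda+\sum_i\varepsilon_i.
\]
This defines $e$ and the $m_i$. Note that $\mathcal G\cdot\widetilde L_j=0$ and $\mathcal C_1\cdot\widetilde L_j=2$.

Each line has at least three points $p_i$ lying on no other line. So no difference $\varepsilon_i-\varepsilon_{i'}$ with $i\neq i'$ is in the span of the $\widetilde L_j$. Hence we can choose $A$ such that the positive numbers $\mathcal G\cdot\varepsilon_i$ are distinct. We then replace $A$ by a large and divisible multiple. Now $\mathcal G$ is integral, and the $m_i$ are large and distinct.

Let $\Delta$ be one of $0$, $\mathcal C_1-\mathcal G$ and $\mathcal C_1-\mathcal G-\varepsilon_i$. These classes do not depend on $A$, so we may assume $H^1(A+\Delta)=0$. We pass from $A+\Delta$ to $\mathcal G+\Delta$ by adding the $\widetilde L_j$ one at a time. At each step the new divisor has non-negative degree on the line added. So $H^1$ remains zero, and restriction to that line is surjective. We conclude that
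\[
H^1(\mathcal G)=H^1(\mathcal C_1)=H^1(\mathcal C_1-\varepsilon_i)=0,
\]
and that a general member of $|\mathcal G|$ misses the $\widetilde L_j$.

Item (i). For every configuration we have $V_0=H^0(\mathcal C)\simeq H^0(\mathcal G)$, because $\mathcal C\cdot\widetilde L_j<0$. The vanishing of $H^1(\mathcal G)$ and $H^1(\mathcal C_1)$ persists near $\pi$. The first gives the claim for $V_0$. The second shows that the points $p_i$, with multiplicities $m_i-1$ or less, impose independent conditions in every degree larger than $e$.

Item (ii). The system $|\mathcal G|$ embeds the complement of the $\widetilde L_j$. By Bertini's theorem, its general member is smooth, irreducible and transversal to the $\varepsilon_i$. This gives the first condition for being good. The tangent curve of $X^1$ at $p_i$ has equation $\sum x^jf_j$, where $f_j$ is the part of degree $m_i-j$ of $F_{e+j}$ in local coordinates at $p_i$. The binary form $f_0$ has distinct roots. By the vanishings above, the $f_j$ with $j\geq1$ can be chosen arbitrarily. So this curve is smooth for general $F$.

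Item (iii). We have $K\cdot\Gamma=(\mathcal C-2\lambda+2\sum\varepsilon_i)\cdot\widetilde\Gamma$. For $\Gamma=L_j$ this equals $k_j-1$. For $\Gamma=G$ it equals $\mathcal G^2$ up to a term linear in $A$, so it is large. So are the numbers $m_i(m_i-2)$.
\end{proof}

We fix these integers and shrink $\mathcal P$ around $\pi$. As $\mathcal P$ is reduced, the $V_j$ are vector bundles on it. For $N\geq e+\max m_i$, let $\Sigma_N\subset\bigoplus_{j\leq N-e}V_j$ be the open subscheme of good polynomials. Blowing up the origin and then the sections $p_i$ gives a simultaneous minimal resolution over $\Sigma_N$. Its weighted dual graph is constant and independent of $N$.

\begin{lemma}\label{lem:mono}
The morphism $\Sigma_N\to\mathbf A_N$ is a monomorphism.
\end{lemma}

\begin{proof}
The point $p_i$ is the only point of multiplicity $m_i$ on the tangent curve, and the lines are determined by the points. So the morphism is injective on geometric points. A first-order motion of $p_i$ with $F$ fixed would give a constant vector field annihilating the initial binary form at $p_i$. A binary form of degree at least two with this property has a repeated root, in any characteristic. Hence the morphism is also unramified.
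\end{proof}

\begin{proposition}\label{prop:lift}
Let $\bF\in\mathbf A_N(R)$ vanish along the zero section, and assume that $F$ comes from $\Sigma_N$. If the generic fibre $X'$ satisfies $\kappa(X')\geq\kappa(X)$ at the origin, then $\bF$ comes from $\Sigma_N(R)$ after a finite extension of $R$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:equi}, $\bF$ has order $e$. Blowing up the zero section gives a flat family with fibres $X^1$ and $(X')^1$. The tangent curve of $X'$ is reduced, so $(X')^1$ has finitely many singular points $\sigma$ on its exceptional divisor. Each of them specializes to some $p_i$.

Resolve these points minimally. The result is a resolution of $X'$ on which $-K^2$ equals $e(e-2)^2+\sum_\sigma\kappa(\sigma)$. Since $-K^2$ is smallest on the minimal resolution, \eqref{eq:inv} gives
\[
\sum_\sigma\kappa(\sigma)\geq\sum_im_i(m_i-2)^2=\sum_i\kappa(X^1,p_i).
\]
We apply Theorem \ref{thm:equi} at each $p_i$. By its first part, the points specializing to $p_i$ contribute exactly $\kappa(X^1,p_i)$. By its second part, there is a section $\mathbf p_i$ of the exceptional plane $\PP^2_R$, through $p_i$, along which $\bF^1$ has multiplicity $m_i$. In other words, $\bF_{e+j}$ has multiplicity at least $m_i-j$ along $\mathbf p_i$.

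It remains to lift the lines. Blow up the $\mathbf p_i$ in $\PP^2_R$, and subtract $\sum m_i\varepsilon_i$ from the total transform of $\{\bF_e=0\}$. We obtain an effective relative Cartier divisor. Its closed fibre is the disjoint union of the $\widetilde L_j$ and of the strict transform of $G$. As $R$ is complete, each connected component lifts. The lift of $\widetilde L_j$ has class $\lambda-\sum_{p_i\in L_j}\varepsilon_i$. So it comes from a line $\mathbf L_j\subset\PP^2_R$ containing all the $\mathbf p_i$ with $p_i\in L_j$. Thus all concurrences persist. The remaining conditions defining $\mathcal P$ and $\Sigma_N$ are open.
\end{proof}

\section{The local structure of the punctual Hilbert scheme}\label{sec:main}

\begin{theorem}\label{thm:main}
Let $B$ be a reduced scheme of finite type over $\ZZ$ and let $b\in B$. Then, for some $d$, the pair $(B,b)$ occurs stably in the open subscheme of $\cH_d$ parameterizing complete intersections.
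\end{theorem}

\begin{proof}
We may assume that $B$ is affine, and we keep the notations of Section \ref{sec:arr}. Let $c$ be the number of monomials of degree less than $e+\max m_i$. We take a large integer $n$, depending only on the numerical data of Section \ref{sec:arr}, and we set
\[
\delta=\tfrac12(n^2+n)\kappa,\qquad w=nK\cdot E,\qquad d=w\delta.
\]
Finally, we take $N$ large with respect to $n$. In this proof, ``bounded'' means bounded independently of $n$ and $N$.

\smallskip
\textbf{Step 1: a family of complete intersections.} Let $F\in\Sigma_N$. By Theorem \ref{thm:van} and \eqref{eq:RR}, the ideal $\fa_{nZ}$ has constant colength $\frac12(n^2-n)\kappa+p_g$, and its formation commutes with base change. Hence the polynomials $g\in\mathbf A_N$ lying in it form a vector bundle over $\Sigma_N$.

The bundle $\cO(nK)$ is very ample on $E$, and $\fa_{nZ}$ surjects onto $H^0(E,\cO(nK))$. So, for general $g$, the divisor of $g$ on $\tX$ is $nZ$ plus a curve meeting $E$ transversally at $w$ distinct points. We impose this open condition. The curve $Q=O/(g)$ then has $w$ smooth branches, and $\ell(\widetilde Q/Q)=\delta$ by \eqref{eq:delta}.

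The ideal $\m^\delta\widetilde Q$ is contained in $Q$, where it has colength $d-\delta$. The polynomials $h\in\mathbf A_N$ lying in it form the kernel of a map of vector bundles of constant rank over a reduced base. So they form a vector bundle. We impose the open condition that $h$ has order exactly $\delta$ on each branch. Then $(F,g,h)$ has colength $d$ at the origin.

Let $\mathcal V$ be the resulting scheme of triples $(F,g,h)$. It is covered by open subschemes of affine spaces over $B$. Let $\xi=(F,g,h)$ now denote the generic point of its fibre over $b$. By construction,
\begin{equation}\label{eq:td}
\td(\xi)=\td(F)+2\nu-d+n\kappa-p_g,\qquad\td(F)\geq\nu-c.
\end{equation}

Let $\mathcal T$ parameterize an ideal $J\in\cH_d$ together with three polynomials of degree at most $N$ in $J$ that generate $J$ at the origin. It is an open subscheme of a vector bundle over $\cH_d$. The ideals $(F,g,h)+\m^d$ have constant colength over the reduced scheme $\mathcal V$. So they define a morphism $\mathcal V\to\mathcal T$, which is a monomorphism by Lemma \ref{lem:mono}. It suffices to prove that it is an open immersion near $\xi$.

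We apply Lemma \ref{lem:open}. Consider a morphism $\Spec R\to\mathcal T$ sending the closed point to $\xi$, given by $(\bF,\mathbf g,\mathbf h)$. Let $\xi'=(F',g',h')$ be its generic point.

\smallskip
\textbf{Step 2: the surface deforms within $\Sigma_N$.} The surface $X'=\{F'=0\}$ has at worst an isolated singularity at the origin, and $(F',g',h')$ has colength $d$ there. The curve $F'=g'=0$ is reduced at the origin, and its $\delta$-invariant there is at most $\delta$. This is the usual semicontinuity: the normalization of the family of curves, modulo its structure sheaf, is flat over $R$, and its closed fibre embeds in $\widetilde Q/Q$.

Let $D_0$, $\mu_i$ and $D$ be attached to $g'$ on $X'$ as in Proposition \ref{prop:count}. Put $\rho=\td(F')-\td(F)$, so that $\rho\leq c$. Let $\Omega$ be the algebraic closure of the field of definition of $F'$. From $\td(\xi')\geq\td(\xi)$ and \eqref{eq:td}, we get
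\begin{equation}\label{eq:lower}
\td_\Omega(g',h')\geq2\nu-d+n\kappa-p_g-\rho.
\end{equation}
Proposition \ref{prop:count} (i) then gives
\begin{equation}\label{eq:key}
K\cdot D_0-\sum(\mu_i-1)\geq n\kappa-p_g-c.
\end{equation}
Here the intersection number is computed on the minimal resolution of $X'$, while $\kappa$ and $p_g$ are the constants \eqref{eq:inv}. By \eqref{eq:delta}, $-D_0^2\leq2\delta$. So \eqref{eq:CS} yields
\[
\sqrt{\kappa(X')\,\kappa\,(n^2+n)}\geq n\kappa-p_g-c.
\]
Since $\kappa(X')$ is an integer and $n$ is large, $\kappa(X')\geq\kappa$. By Proposition \ref{prop:lift}, $\bF$ comes from $\Sigma_N(R)$.

In particular, $X'$ and $X$ have a simultaneous resolution and the same $p_g$. Moreover, $\Sigma_N$ is smooth over $B$ and $F$ is generic in its fibre. Hence the bound on $\rho$ improves to $\rho\leq\dim B$.

\smallskip
\textbf{Step 3: the cycle of $g'$ is $nZ$.} We identify the cycles on the two resolutions. Orders of vanishing can only increase under specialization, so $\Delta=nZ-D_0\geq0$. By \eqref{eq:key},
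\[
K\cdot\Delta+\sum(\mu_i-1)\leq p_g+c.
\]
So $\Delta$, the number of the $\mu_i$ and their values are all bounded.

We claim that $H^1(\cO(-D))=0$. The sheaf $\cO(-\sum\mu_iE_i^*)$ has no higher direct image on the minimal resolution, by the argument for \eqref{eq:low} applied to smooth points. Its direct image $\mathcal I$ contains a product $\mathcal M=\prod_q\m_q^a$, where $a$ and the number of points $q$ are bounded. Hence $H^1(\cO(-D))=H^1(\mathcal I(-D_0))$ is a quotient of $H^1(\mathcal M(-D_0))$. The divisor $-D_0-K=(n-1)K+\Delta$ has large degree on every exceptional curve. So Theorem \ref{thm:van}, applied on the blow-up at the points $q$, shows that the last group vanishes.

We can now compare \eqref{eq:lower} with Proposition \ref{prop:count} (ii). We obtain
\[
K\cdot\Delta\leq\rho\leq\dim B.
\]
By Proposition \ref{prop:good} (iii), $\Delta=0$.

\smallskip
\textbf{Step 4: conclusion.} By Step 3, $\mathbf g$ is a section of $\cO(-nZ)$ on the simultaneous resolution. Its zero scheme is transversal to $E$, because this holds on the closed fibre. So the $w$ branches of the curve extend over $R$. On each of them, the order of $h'$ is at most the order $\delta$ of $h$. The sum of these orders is the colength $d=w\delta$ of $(F',g',h')$ at the origin. Hence they all equal $\delta$, and $(\bF,\mathbf g,\mathbf h)\in\mathcal V(R)$.
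\end{proof}

\section{Quot schemes, commuting matrices and nested Hilbert schemes}\label{sec:cor}

The \emph{punctual Quot scheme} is the locus of quotients of $\cO^m_{\PP^n}$ with constant Hilbert polynomial $d$ that are supported at the origin of $\A^n\subset\PP^n$. For $m=1$ it is the punctual Hilbert scheme. All schemes in this section carry their reduced structure.

\begin{corollary}\label{cor:quot}
Fix $n\geq3$ and $m\geq1$. Every pointed reduced scheme of finite type over $\ZZ$ occurs stably, for some $d$, in the punctual Quot scheme of $\cO^m_{\PP^n}$. The same holds for the scheme of $n$-tuples of commuting nilpotent $d\times d$ matrices.
\end{corollary}

\begin{proof}
Consider the open locus where the first generator generates the quotient as a module over the first three variables. A point of this locus is given by an algebra in $\cH_d$, by $n-3$ elements of its maximal ideal and by $m-1$ arbitrary elements. So the locus is a vector bundle over $\cH_d$. For matrices, consider the open locus where the first basis vector is cyclic. It is obtained from the case $m=1$ by choosing a basis of the algebra that starts with $1$. In both cases we conclude by Theorem \ref{thm:main}.
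\end{proof}

\begin{corollary}\label{cor:bir}\
\begin{enumerate}[(i)]
\item Every integral scheme of finite type over $\ZZ$ is stably birational to an irreducible component of some $\cH_d$. The same holds for each of the schemes of Corollary \ref{cor:quot}.
\item Every variety over $\overline\QQ$ or $\overline{\mathbb F}_p$ is stably birational to a component of a punctual Hilbert scheme of $\A^3$ over that field.
\item For every prime $p$ there is a finite local algebra $\overline{\mathbb F}_p[[x,y,z]]/(F,g,h)$ such that every finite flat lift of it to a discrete valuation ring of characteristic zero has geometrically disconnected generic fibre.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), let $b$ be the generic point of $B$. For (ii), descend the variety to a number field or a finite field, apply (i) to a model over $\ZZ$, and extend scalars. For (iii), take $B=\Spec\mathbb F_p$. We obtain a non-empty open subset of $\cH_d$ that consists of complete intersections and lies in characteristic $p$. Choose a closed point in it. A lift of this algebra embeds in $\A^3$. If its generic fibre were geometrically connected, a finite extension and a translation would give a generization in $\cH_d$ of characteristic zero.
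\end{proof}

The condition on the support can also be imposed by a second subscheme. Let $\Hilb^{d,d'}(\A^3)$ be the nested Hilbert scheme of pairs $T\subset T'$ of lengths $d$ and $d'$, with arbitrary supports. We refer to \cite{GL} for recent results on nested Hilbert schemes.

\begin{corollary}\label{cor:nested}
Every singularity type of a reduced scheme of finite type over $\overline\QQ$ appears on some $\Hilb^{d,d'}(\A^3_{\overline\QQ})$.
\end{corollary}

\begin{proof}
Choose $d$ by Theorem \ref{thm:main}. As in \cite{Ia}, the ideals between $\m^{j+1}$ and $\m^j$ give families of dimension of order $j^4$ and colength of order $j^3$. So there is a least $d'$ for which $\Hilb^{d'}(\A^3)$ has a component of dimension larger than $2dd'$. By minimality, its general member $T'$ is supported at one point, say the origin.

Let $I$ be the ideal of $T'$, and let $f\in I$ have minimal order $o$. In general coordinates, the completed local ring of $\{f=0\}$ is free of rank $o$ over $S=\overline\QQ[[x,y]]$. The Euler characteristic of $\mathrm{Ext}^\bullet_S(\cO_{T'},\cO_{T'})$ vanishes, and $\mathrm{Ext}^2_S$ is dual to $\Hom_S$. Therefore
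\[
\dim\Hom_S(I/(f),\cO_{T'})=od'+\dim\Hom_S(\cO_{T'},\cO_{T'})\leq2od'.
\]
So the tangent space $\Hom(I,\cO_{T'})$ has dimension at most $(2o+1)d'$. This forces $o\geq d$.

Hence the subschemes of length $d$ of $T'$ are exactly the subschemes of $\A^3$ of length $d$ supported at the same point. Let $W$ be a smooth open subset of the component, consisting of such $T'$ and meeting no other component. Translation by the support identifies the preimage of $W$ in $\Hilb^{d,d'}(\A^3)$ with $W\times(\cH_d)_{\overline\QQ}$.
\end{proof}

\section{An example: general complete intersections}\label{sec:ex}

The argument gives explicit components even without an arrangement. Work in characteristic zero and fix $e\geq3$. Let $\Sigma_N$ be the space of polynomials of order $e$ with smooth tangent curve. Then $Z=(e-2)E$, $\kappa=e(e-2)^2$ and $p_g=\binom e3$. Theorem \ref{thm:equi} replaces Proposition \ref{prop:lift}. The proof of Theorem \ref{thm:main} applies, with $\rho=0$ at the end of Step 2.

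Here $\fa_{nZ}=\m^{(e-2)n}$, and $\m^\delta\widetilde Q=\m^\delta Q$ because the branches have distinct tangents. So, for $n\gg0$, the ideals generated by three general power series of orders
\[
e,\qquad(e-2)n,\qquad\delta=\tfrac12e(e-2)^2(n^2+n)
\]
are dense in a component of the punctual Hilbert scheme of length $d=e(e-2)n\delta$. The fibres of $\mathcal T\to\cH_d$ have dimension $3\nu-3d$. By \eqref{eq:td}, this component has dimension
\[
2d+ne(e-2)^2-\binom{e+2}3-\binom e3.
\]
For $e=3$ this is $2d+3n-11$, whereas the curvilinear component has dimension $2d-2$.

\section{Conclusions}

We proved that punctual Hilbert and Quot schemes, which are irreducible in dimension two, have every reduced singularity type and every stable birational type of component in dimension three (Theorem \ref{thm:main}, Corollaries \ref{cor:quot} and \ref{cor:bir}). The neighbourhoods were determined by counting parameters on a resolution (Proposition \ref{prop:count}) and by the semicontinuity of the canonical cycle (Theorem \ref{thm:equi}), with no computation of their tangent spaces.

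The method tests deformations only over discrete valuation rings, so it gives no information on nilpotents. It also says nothing about the singularities of the full scheme $\Hilb^d(\A^3)$, which is smooth at the points of Theorem \ref{thm:main}. Finally, the lengths $d$ that we obtain are very large. It would be interesting to find, for instance with the charts of \cite{ABRS}, the least length at which an irrational component appears.

\end{document}
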